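\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theorem*}{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}

\title{Irrational segments in the rotation theory of the torus}
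\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The rotation set of a torus homeomorphism isotopic to the identity is a compact convex subset of the plane. Franks and Misiurewicz conjectured that a segment without rational points is never a rotation set, and Avila found a counterexample. We prove that counterexamples are the rule: every segment contained in a line of irrational slope without rational points is the rotation set of a minimal area-preserving homeomorphism. This completes the classification of the rotation sets of minimal torus homeomorphisms. We then show that such a segment is never a side of a polygonal rotation set. Hence almost every segment is a rotation set, while almost no polygon is. Both proofs study how a proper trajectory cuts an ordered family of orbits, which resembles a point of view introduced by Schuback in foliated Brouwer theory.
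\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a homeomorphism of $\T^2=\R^2/\Z^2$ isotopic to the identity, and let $F:\R^2\to\R^2$ be a lift of $f$. The \emph{rotation set} $\rho(F)$ consists of all limits
$$\lim_{j\to\infty}\frac{F^{n_j}(z_j)-z_j}{n_j},\qquad z_j\in\R^2,\quad n_j\to+\infty .$$
It was introduced by Misiurewicz and Ziemian \cite{MZ}, who proved that it is compact and convex. A basic problem of the theory is to decide which compact convex sets arise in this way. Kwapisz realized all polygons with rational vertices \cite{Kw92}, and non-polygonal examples appear in \cite{Kw95,BCH}. The first obstruction is due to Le Calvez and Tal \cite[Theorem C]{LT}: a segment of irrational slope in the boundary of a rotation set has no rational point in its interior.

For segments, Franks and Misiurewicz \cite{FM} proposed an answer in 1990. They conjectured that a segment which is a rotation set either has rational slope and contains a rational point, or has irrational slope and a rational endpoint. In 2014, Avila presented a minimal $C^\infty$ diffeomorphism whose rotation set is a segment of irrational slope without rational points (see the accounts in \cite{BCJ,Koc,KPS}). Soon afterwards, the possibilities for minimal homeomorphisms were narrowed down, building on the bounded deviation theorem of Kocsard \cite{Koc}.

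\begin{theorem*}[Koropecki--Passeggi--Sambarino {\cite[Theorem II]{KPS}}]
If $f$ is minimal and $\rho(F)$ is not a point, then $\rho(F)$ is a segment of irrational slope that contains no rational point.
\end{theorem*}

These results do not say which of the remaining segments occur. Avila's example shows that some do. To our knowledge, no construction was available for a segment given in advance, and it was not known whether the conjecture holds for Lebesgue almost every segment.

In this work we answer both questions. Our point of view resembles that of Schuback \cite{Sch}, who represents each orbit of a Brouwer homeomorphism by a proper line transverse to a foliation. The asymptotic position of the orbit is recorded by a cut in a totally ordered family of leaves, and two trajectories need to cross only when their order changes, and then only once. We consider cuts in ordered families of orbits with a common rotation vector. The statements of this kind that we need are proved directly, and no theorem of \cite{Sch} is assumed.

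\subsection*{Description of the results}

Segments are always compact and not reduced to a point. Vertical lines count as having rational slope.

\begin{definition}
A line $\Delta\subset\R^2$ is \emph{totally irrational} if its slope is irrational and $\Delta\cap\Q^2=\varnothing$.
\end{definition}

\begin{thmx}\label{thm:A}
Let $I\subset\R^2$ be a compact convex set with more than one point. The following statements are equivalent:
\begin{enumerate}[label=\textup{\textbf{(\roman*)}}]
\item $I$ is a segment contained in a totally irrational line.
\item $I$ is the rotation set of a lift of a minimal area-preserving homeomorphism of $\T^2$.
\item $I$ is the rotation set of a lift of a minimal homeomorphism of $\T^2$.
\end{enumerate}
\end{thmx}

The main implication is (i)$\Rightarrow$(ii). It requires no Liouville condition on the line and no condition on the endpoints. For instance, every segment of the line $y=\sqrt2\,x+\sqrt3$ is a rotation set. Unlike Avila's example, our maps are not claimed to be differentiable. The implication (iii)$\Rightarrow$(i) is stated in \cite{KPS} for diffeomorphisms, and its extension to homeomorphisms is short.

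The examples preserve the foliation of the plane by lines parallel to $I$. Write the totally irrational line as $\Delta=u+\R w$, and let $\G_1$ be the set of homeomorphisms of the form
$$G(z)=z+u+\varphi_G(z)\,w,\qquad \varphi_G:\R^2\to\R\ \text{ continuous and $\Z^2$-periodic}.$$
We write $G<G'$ if $\varphi_G<\varphi_{G'}$ everywhere. The rotation set of $G\in\G_1$ has the form $u+[\tau^-(G),\tau^+(G)]\,w$.

\begin{thmx}\label{thm:B}
Let $G^-<G^+$ be elements of $\G_1$, and let $\tau^+(G^-)<a<b<\tau^-(G^+)$. Then there exists $F\in\G_1$ with $G^-<F<G^+$ that lifts a minimal homeomorphism and satisfies
$$\rho(F)=u+[a,b]\,w .$$
\end{thmx}

To prove it, we squeeze a slow map and a fast map towards each other while keeping their speeds apart. The speed of the fast map is sustained by a sparse ordered family of trajectories. A slow orbit is delayed whenever it crosses one of them, but it crosses each at most once, so the total delay is negligible. As in the method of Anosov and Katok \cite{AK}, the result is a limit of conjugates of translations. Here convergence comes from the order instead of fast rational approximation, which is why the segment can be prescribed.

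Our last result shows that this flexibility is lost for polygons. An \emph{edge} of a compact convex set with non-empty interior is a maximal segment in its boundary. A \emph{corner} is a boundary point with more than one supporting line.

\begin{thmx}\label{thm:C}
Let $F$ be a lift of a torus homeomorphism isotopic to the identity such that $\rho(F)$ has non-empty interior. Let $[v,v']$ be an edge of $\rho(F)$ with irrational slope. If $v$ is a corner, then $v\in\Q^2$ or $v'\in\Q^2$.
\end{thmx}

Thus every side of irrational slope of a polygonal rotation set has a rational endpoint. The obstruction of \cite{LT} excludes only a set of polygons of measure zero. Since almost every pair of points spans a totally irrational line, Theorems \ref{thm:A} and \ref{thm:C} give the following.

\begin{corollary}
For Lebesgue almost every $(v,v')\in\R^2\times\R^2$, the segment $[v,v']$ is a rotation set. For each $m\geq3$, Lebesgue almost every convex $m$-gon is not a rotation set.
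\end{corollary}

\section{Preliminaries}

\subsection{Rotation sets}\label{sec:rot}

The lifts of torus homeomorphisms isotopic to the identity are exactly the homeomorphisms of $\R^2$ commuting with the integer translations. Conjugating $F$ by such a lift does not change $\rho(F)$. Moreover, $\rho(F^q+p)=q\rho(F)+p$ for $q\in\Z\setminus\{0\}$ and $p\in\Z^2$.

The \emph{rotation vector} of an $f$-invariant probability measure $\mu$ is $\int(F-\Id)\,d\mu$. Every extreme point of $\rho(F)$ is the rotation vector of an ergodic measure \cite{MZ}. We denote by $\tilde\mu$ the $\Z^2$-periodic lift of $\mu$ to the plane.

Besides the theorem of Koropecki, Passeggi and Sambarino, we use the following two results.

\begin{theorem*}[Le Calvez--Tal {\cite[Theorem D]{LT}}]
If $\rho(F)$ has non-empty interior, then the distance from $F^n(z)-z$ to $n\rho(F)$ is bounded independently of $z\in\R^2$ and $n\geq1$.
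\end{theorem*}

\begin{theorem*}[Oxtoby--Ulam \cite{OU}]
Any non-atomic Borel probability measure with full support on $\T^2$ is sent to the Lebesgue measure by some homeomorphism.
\end{theorem*}

After composition with a linear automorphism, this homeomorphism is isotopic to the identity.

\subsection{Maps preserving a linear foliation}\label{sec:leafwise}

Until the end of Section \ref{sec:squeeze}, we fix a totally irrational line $\Delta=u+\R w$. Since $0\notin\Delta$, there is a linear form $\lambda$ with $\lambda(u)=0$ and $\lambda(w)=1$. Let $\F$ be the foliation of $\R^2$ by the lines directed by $w$. Each leaf is ordered by $\lambda$, and distances along leaves are measured with $\lambda$.

For $n\in\Z$, let $\G_n$ be the set of homeomorphisms
$$G(z)=z+nu+\varphi_G(z)\,w,$$
where $\varphi_G$ is continuous and $\Z^2$-periodic. We call $n$ the \emph{degree} of $G$. A continuous periodic function $\varphi$ defines an element of $\G_n$ if and only if $t\mapsto t+\varphi(z+tw)$ is strictly increasing for every $z$. The union of the sets $\G_n$ is a group, degrees add under composition, and
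$$\varphi_G=\lambda\circ G-\lambda,\qquad \varphi_{GG'}=\varphi_G\circ G'+\varphi_{G'}.$$
This group contains the translations
$$S_t(z)=z+tw\quad\text{(degree $0$)},\qquad R_c(z)=z+u+cw\quad\text{(degree $1$)}.$$

For $G,G'$ of the same degree, we write $G\leq G'$ if $\varphi_G\leq\varphi_{G'}$, and $G<G'$ if the inequality is everywhere strict. Both relations are preserved by composition on either side and reversed by inversion. The function $\max(\varphi_G,\varphi_{G'})$ defines an element $\max(G,G')$ of the same degree. We set $|G-G'|=\max|\varphi_G-\varphi_{G'}|$.

For $G\in\G_1$, subadditivity allows us to define
$$\tau^+(G)=\lim_{n\to\infty}\frac{\max\varphi_{G^n}}{n}=\inf_{n\geq1}\frac{\max\varphi_{G^n}}{n},\qquad
\tau^-(G)=\lim_{n\to\infty}\frac{\min\varphi_{G^n}}{n}=\sup_{n\geq1}\frac{\min\varphi_{G^n}}{n}.$$

\begin{lemma}\label{lem:tau}
The functions $\tau^\pm:\G_1\to\R$ have the following properties:
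\begin{enumerate}[label=\textup{\textbf{(\roman*)}}]
\item $\rho(G)=u+[\tau^-(G),\tau^+(G)]\,w$.
\item They are non-decreasing, and invariant under conjugation by $\G_0$.
\item For uniform convergence, $\tau^+$ is upper semicontinuous and $\tau^-$ is lower semicontinuous.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $G^n(z)-z=nu+\varphi_{G^n}(z)w$, and $\varphi_{G^n}$ takes every value between its extrema. This gives (i). If $G\leq G'$, then $G^n\leq G'^n$ for $n\geq1$. Conjugation by $H\in\G_0$ changes the extrema of $\varphi_{G^n}$ by at most $2\max|\varphi_H|$. This gives (ii). Finally, $\tau^+$ is an infimum and $\tau^-$ is a supremum of continuous functions of $G$.
\end{proof}

\subsection{Sparse resonances}

The next lemma is the only arithmetic input of the construction.

\begin{lemma}\label{lem:kronecker}
The following statements hold:
\begin{enumerate}[label=\textup{\textbf{(\roman*)}}]
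\item For all but countably many $c\in\R$, the map $R_c$ induces a minimal translation of $\T^2$.
\item For every non-empty open interval $J$ and every $P_0>0$, there exist $c\in J$ and $k\in\Z^2$ such that
$$0<k\cdot w<1/P_0\qquad\text{and}\qquad k\cdot(u+cw)\in\Z .$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $k\in\Z^2\setminus\{0\}$ we have $k\cdot w\neq0$. Hence $k\cdot(u+cw)\in\Z$ holds for only countably many $c$, which proves (i).

For (ii), consider the subgroup
$$\Lambda=\{(k\cdot w,\ k\cdot u+p)\mid k\in\Z^2,\ p\in\Z\}\subset\R^2.$$
Suppose that $(s,t)\in\R^2$ has integer scalar product with every element of $\Lambda$. Then $t\in\Z$ and $sw+tu\in\Z^2$. If $t\neq0$, then $u+(s/t)w$ is a rational point of $\Delta$, which is excluded. So $t=0$, and then $s=0$ because $w$ has irrational slope. By Kronecker's theorem, $\Lambda$ is dense. It therefore meets the open set $\{(x,y)\mid 0<x<1/P_0,\ -y/x\in J\}$, and we take $c=-y/x$ at a point of the intersection.
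\end{proof}

\section{Ordered trajectories and linear models}\label{sec:models}

Every $G\in\G_1$ sends each leaf $\ell$ of $\F$ to the distinct leaf $\ell+u$. So $G$ is a Brouwer homeomorphism, and $\F$ is a foliation by Brouwer lines of $G$. The polygonal line through the successive points of an orbit is a proper transverse trajectory in the sense of \cite{Sch}.

Consider an orbit $(z_n)$ of $G$ and an orbit $(z'_n)$ of $G'\geq G$, with $z_0$ and $z_0'$ on the same leaf. If $z_n\leq z'_n$, then $z_{n+1}\leq z'_{n+1}$. Hence the order of the two trajectories changes at most once, and it never changes if $G=G'$. We first use this monotonicity to place a conjugate of a translation between a slow map and a fast one.

\begin{proposition}\label{prop:linear}
Let $G^-<G^+$ be elements of $\G_1$, and let $\tau^+(G^-)<c<\tau^-(G^+)$. Then there exists $H\in\G_0$ such that $G^-<H^{-1}R_cH<G^+$.
\end{proposition}

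\begin{proof}
For $G$ of degree $n$, set $D_G=\varphi_G-nc$. Then $D_{GG'}=D_G\circ G'+D_{G'}$. We consider words in the two letters
$$A_+=G^+\qquad\text{and}\qquad A_-=(G^-)^{-1},$$
and identify a word with the composition of its letters. The \emph{initial subwords} of a word are those applied first.

We have $A_->A_+^{-1}$ and $A_+>A_-^{-1}$. Hence a word $W$ of degree $n\in\Z$ satisfies both $W\geq A_+^n$ and $W\geq A_-^{-n}$. By the choice of $c$, there are $\gamma,C>0$ such that $D_{A_\pm^n}\geq\gamma n-C$ for all $n\geq0$. Therefore, every word satisfies
\begin{equation}\label{eq:word}
D_W\geq\gamma\,|\deg W|-C .
\end{equation}

\begin{claim}\label{claim:words}
There exists $N\geq1$ such that $D_W\geq1$ for every word $W$ of length $N$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:words}]
Fix an integer $m$ with $\gamma m-2C\geq1$. Since $A_+A_->\Id$, there is $\gamma'>0$ such that
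$$D_{A_+^{-j}(A_+A_-)A_+^{j}}\geq\gamma'\qquad\text{for all } |j|\leq 2m .$$
Let $V$ be a non-empty word of degree $0$ whose initial subwords have degrees in $[-2m,2m]$. It can be written $V=V''A_-V'$, and $j=\deg V'$ satisfies $|j|\leq2m$. Then $V\geq A_+^{1-j}A_-A_+^j$, so $D_V\geq\gamma'$.

Now let $W$ have length $N$. If some initial subword has degree at least $m$ in absolute value, we apply \eqref{eq:word} to it and to the rest of $W$, and obtain $D_W\geq\gamma m-2C\geq1$. Otherwise, at least $N/(2m)$ initial subwords have the same degree. Cutting $W$ at these places, we get an initial word, a final word, and at least $N/(2m)-1$ words $V$ as above. Thus $D_W\geq(N/(2m)-1)\gamma'-2C$, which exceeds $1$ when $N$ is large.
\end{proof}

We conclude with a variant of the averaging used by Herman for circle maps \cite{Her}. Define
$$h_j(z)=\min_{W\text{ of length }j}\bigl(\lambda(W(z))-c\deg W\bigr),\qquad h=\frac1N\sum_{j=0}^{N-1}h_j .$$
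Each $h_j$ is strictly increasing along the leaves, and $h_j-\lambda=\min_W D_W$ is continuous and periodic. Hence there is $H\in\G_0$ with $\lambda\circ H=h$. By definition, $h_j\circ A_\pm\mp c\geq h_{j+1}$. Summing over $j$ and using the claim, we get
$$h\circ A_\pm\mp c-h\ \geq\ \frac{h_N-h_0}{N}\ \geq\ \frac1N .$$
This means that $h\circ G^-<h+c<h\circ G^+$, that is, $HG^-<R_cH<HG^+$.
\end{proof}

\section{Squeezing along sparse barriers}\label{sec:squeeze}

In this section we prove Theorem \ref{thm:B}. Fix $a<b$. A pair $(G^-,G^+)$ of elements of $\G_1$ is called \emph{admissible} if
$$G^-<G^+,\qquad \tau^+(G^-)<a,\qquad \tau^-(G^+)>b .$$
The theorem will follow by iterating the next statement.

\begin{proposition}\label{prop:squeeze}
Let $(G^-,G^+)$ be admissible, let $\eps,\delta>0$, and let $O\subset\R^2$ be a non-empty $\Z^2$-invariant open set. There exists an admissible pair $(E^-,E^+)$, with $G^-<E^-<E^+<G^+$, such that:
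\begin{enumerate}[label=\textup{\textbf{(\roman*)}}]
\item $\tau^-(E^-)>a-\eps$ and $\tau^+(E^+)<b+\eps$.
\item $|E^+-E^-|<\delta$ and $|(E^+)^{-1}-(E^-)^{-1}|<\delta$.
\item If $F\in\G_1$ and $E^-\leq F\leq E^+$, then every forward orbit of $F$ meets $O$.
\end{enumerate}
\end{proposition}

\subsection{Construction of the new pair}\label{sec:construction}

By Lemma \ref{lem:kronecker}(i), we can choose
$$\max(\tau^+(G^-),a-\eps)<a'<a,\qquad b<b'<\min(\tau^-(G^+),b+\eps),$$
so that $R_{a'}$ and $R_{b'}$ induce minimal translations. Proposition \ref{prop:linear} gives a conjugate of $R_{b'}$ strictly between $G^-$ and $G^+$. Elements of $\G_0$ are uniformly continuous. So, after conjugating and changing $O$ and $\delta$ accordingly, we may assume that $G^-<R_{b'}<G^+$. A second application of Proposition \ref{prop:linear} gives a map $A$, conjugate to $R_{a'}$ by an element of $\G_0$, such that
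$$G^-<A<R_{b'}<G^+ .$$

We now fix several constants, in the order listed. What matters is that all of them are chosen before the barrier.

\begin{enumerate}[label=\textbf{(C\arabic*)},leftmargin=1.3cm,itemsep=4pt]
\item An \emph{$r$-chain of length $N$} for $G\in\G_1$ is a sequence $z_0,\dots,z_N$ with $z_{n+1}=G(z_n)+t_nw$ and $|t_n|\leq r$. Choose $r>0$ and $N\geq1$ such that every $r$-chain of length $N$, for $A$ or for $R_{b'}$, meets $O$. If this were impossible, compactness of $\T^2$ would give a forward orbit of $A$ or of $R_{b'}$ avoiding $O$, contradicting minimality.

\item Choose $0<\sigma\leq r/4$ such that $b<b'-\sigma$, $b'+2\sigma<b+\eps$, and
$$G^-<S_{-\sigma}A,\qquad A<R_{b'-\sigma},\qquad R_{b'+2\sigma}<G^+,\qquad \tau^-(S_{-\sigma}A)>a-\eps .$$
The last condition can be met because $\tau^-$ is lower semicontinuous.

\item Define the positive numbers
$$\kappa=b'-\sigma-\max\varphi_A,\qquad L=2(b'+\sigma-\min\varphi_A),\qquad K=L/2+\sigma .$$

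\item Fix $a''\in(a',a)$ and an integer $N_0\geq1$ with $\varphi_{A^{N_0}}\leq N_0a''$.

\item Let $\delta_A>0$ be the minimum over $z$ of $\lambda(A(z+\delta w))-\lambda(A(z))$. Choose $\eta>0$ with
$$2\eta<\min(\sigma,\ \kappa,\ \delta_A,\ \delta/2).$$
\end{enumerate}

By Lemma \ref{lem:kronecker}(ii), there are $c\in(b'-\sigma,b'+\sigma)$ and $k\in\Z^2$ such that $k\cdot(u+cw)\in\Z$ and such that $P=1/(k\cdot w)$ is positive and as large as we wish. The \emph{barrier} is the set
$$\Sigma=\{z\in\R^2\mid k\cdot z\in\Z\}.$$
It is invariant under $\Z^2$ and under $R_c$, and it meets each leaf in an arithmetic progression of step $P$. The distance to $\Sigma$ along the leaves is
$$d(z)=P\cdot\operatorname{dist}(k\cdot z,\Z).$$
This function is continuous, $\Z^2$-periodic and $1$-Lipschitz along the leaves. Thus $\varphi_B=c-d/2$ defines a map $B\in\G_1$. We set
$$E=\max(A,B),\qquad E^-=S_{-\eta}E,\qquad E^+=S_\eta E .$$
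By (C3), we have
\begin{equation}\label{eq:E}
-\tfrac12\min(d,L)\ \leq\ \varphi_E-c\ \leq\ -\min(d/2,\kappa),\qquad\text{and}\qquad E=A\ \text{ on }\{d\geq L\}.
\end{equation}

\subsection{Orbit induced cuts of the barrier}\label{sec:barriercuts}

Let $F\in\G_1$ satisfy $E^-\leq F\leq E^+$, and let $(z_n)$ be an orbit of $F$. The orbits of $R_c$ that start in $\Sigma$ on the leaf of $z_0$ form a totally ordered family. At time $n$, the point $z_n$ cuts this family into the orbits lying below it and the remaining ones. To locate the cut, fix a point $z_*\in\Sigma$ on the leaf of $z_0$, and put
$$s_n=\lambda(z_n)-\lambda(R_c^n(z_*)).$$
In this coordinate the barrier orbits are the constants in $P\Z$. Hence $d(z_n)=\operatorname{dist}(s_n,P\Z)$. Since $s_{n+1}-s_n=\varphi_F(z_n)-c$, we deduce from \eqref{eq:E} that
\begin{equation}\label{eq:step}
|s_{n+1}-s_n|\leq K,\qquad s_{n+1}-s_n\leq\eta-\min\bigl(d(z_n)/2,\kappa\bigr).
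\end{equation}

\subsection{Technical lemmas for the proof of Proposition \ref{prop:squeeze}}

\subsubsection*{Technical Lemma 1: The barrier sustains the fast map}

\begin{lemma}\label{lem:fast}
We have $\tau^-(E^+)>b$.
\end{lemma}

\begin{proof}
The map $B$ agrees with $R_c$ on $\Sigma$ and preserves the order along the leaves. So every orbit of $B$ stays between two consecutive barrier orbits, and $\tau^-(B)=c$. Since $E^+\geq B$, we get $\tau^-(E^+)\geq c>b$.
\end{proof}

\subsubsection*{Technical Lemma 2: The slow map crosses each barrier orbit at most once}

\begin{lemma}\label{lem:slow}
If $P$ is large enough, then $\tau^+(E^-)<a$.
\end{lemma}

\begin{proof}
Let $(z_n)$ be an orbit of $E^-$. Since $\varphi_E\leq c$, we have $-K\leq s_{n+1}-s_n\leq-\eta$, so the cut moves in one direction only. Call a time $n$ \emph{delayed} if $d(z_n)<L$. Each point of $P\Z$ accounts for at most $2L/\eta+1$ delayed times. The values $s_0,\dots,s_{M-1}$ lie in an interval of length $KM$. Hence the number of delayed times in $[0,M)$ is at most
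$$\nu(M)=\Bigl(\frac{KM+2L}{P}+1\Bigr)\Bigl(\frac{2L}{\eta}+1\Bigr).$$

Let $M$ be a multiple of $N_0$, and divide $[0,M)$ into blocks of length $N_0$. During a block with no delayed time, the orbit follows the map $S_{-\eta}A\leq A$, so $\lambda(z_n)$ increases by at most $N_0a''$. During any other block, it increases by at most $N_0(b'+\sigma)$. Therefore
$$\max\varphi_{(E^-)^M}\leq Ma''+\nu(M)\,N_0\,(b'+\sigma-a'').$$
Dividing by $M$ and letting $M\to\infty$, we obtain
$$\tau^+(E^-)\leq a''+\frac KP\Bigl(\frac{2L}{\eta}+1\Bigr)N_0\,(b'+\sigma-a'').$$
The right-hand side depends on $(c,k)$ only through $P$, and it is less than $a$ for large $P$.
\end{proof}

\subsubsection*{Technical Lemma 3: Every orbit follows one of the two linear models}

\begin{lemma}\label{lem:dense}
Assume that $P>2(L+NK)+K$. If $F\in\G_1$ and $E^-\leq F\leq E^+$, then every forward orbit $(z_n)_{n\geq0}$ of $F$ meets $O$.
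\end{lemma}

\begin{proof}
We separate two cases.

\emph{Case (1): There are $N$ consecutive times at which $d(z_n)\geq L$.} At these times we have $|\varphi_F(z_n)-\varphi_A(z_n)|\leq\eta\leq r$. So the orbit contains an $r$-chain of length $N$ for $A$, and it meets $O$ by (C1).

\emph{Case (2): There are no such times.} By \eqref{eq:step}, we then have $d(z_n)<L+NK$ for all $n\geq0$. By the assumption on $P$, the point of $P\Z$ nearest to $s_n$ does not depend on $n$. Changing $z_*$, we may assume that it is $0$. Thus $d(z_n)=|s_n|$, and $(s_n)$ is bounded.

Since $2\eta<\min(r/4,\kappa)$, we see from \eqref{eq:step} that $s_{n+1}\leq s_n-\eta$ whenever $|s_n|>r/2$, and that $s_{n+1}\leq s_n+\eta$ always. If $s_n<-r/2$ for some $n$, the sequence tends to $-\infty$, which is impossible. So $s_n\geq-r/2$ for all $n$. The same inequalities show that $s_n\leq r/2$ for some $n$, and that the sequence never exceeds $r/2+\eta$ afterwards. Hence $d(z_n)\leq r$ for all large $n$. For these $n$, \eqref{eq:E} gives
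$$|\varphi_F(z_n)-b'|\leq\eta+r/2+\sigma\leq r .$$
So the orbit contains an $r$-chain of length $N$ for $R_{b'}$, and it meets $O$ by (C1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:squeeze}]
Choose $P$ large enough for Lemmas \ref{lem:slow} and \ref{lem:dense}. The three lemmas show that $(E^-,E^+)$ is admissible and satisfies (iii). We also have
$$S_{-\sigma}A\leq E^-<E^+\leq R_{b'+2\sigma}.$$
By (C2), this gives $G^-<E^-$, $E^+<G^+$, and item (i).

It remains to prove (ii). Clearly $|E^+-E^-|=2\eta<\delta$. Consider two points on the same leaf at distance at least $\delta$. Their images under $A$ are at distance at least $\delta_A$, and their images under $B$ are at distance at least $\delta/2$. So their images under $E=\max(A,B)$ are at distance at least $\min(\delta_A,\delta/2)>2\eta$. Now the points $(E^\pm)^{-1}(z)=E^{-1}(z\mp\eta w)$ lie on the same leaf, and their images under $E$ are at distance $2\eta$. They are therefore at distance less than $\delta$.
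\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

\begin{proof}
Let $(O_j)_{j\geq1}$ be the preimages in $\R^2$ of a countable basis of non-empty open subsets of $\T^2$. Start from $(G_0^-,G_0^+)=(G^-,G^+)$. For $j\geq1$, let $(G^-_j,G^+_j)$ be the pair obtained by applying Proposition \ref{prop:squeeze} to $(G^-_{j-1},G^+_{j-1})$ with $\eps=\delta=1/j$ and $O=O_j$.

The pairs are nested, and so are the pairs of their inverses. By item (ii), the maps $G_j^\pm$ converge uniformly to a common limit $F$, and their inverses converge uniformly as well. Hence $F$ is a homeomorphism, $F\in\G_1$, and $G_j^-<F<G_j^+$ for all $j$. By item (iii), every orbit of $F$ meets every $O_j$. So $F$ lifts a minimal homeomorphism.

Item (i) and the monotonicity of $\tau^\pm$ give $\tau^-(F)\geq a$ and $\tau^+(F)\leq b$. Admissibility and Lemma \ref{lem:tau}(iii) give the reverse inequalities:
$$\tau^-(F)\leq\liminf_j\tau^-(G^-_j)\leq a,\qquad \tau^+(F)\geq\limsup_j\tau^+(G_j^+)\geq b .$$
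Thus $\rho(F)=u+[a,b]\,w$.
\end{proof}

\begin{remark}
Applying Proposition \ref{prop:linear} to the pairs $(G^-_j,G^+_j)$ shows that, for every $c\in[a,b]$, the map $F$ is a uniform limit of conjugates of the translation $R_c$.
\end{remark}

\section{Proof of Theorem \ref{thm:A}}

\begin{proof}
(i)$\Rightarrow$(ii). Write $I=u+[a,b]\,w$, and apply Theorem \ref{thm:B} to $G^-=R_{a-1}$ and $G^+=R_{b+1}$. We obtain a minimal homeomorphism having a lift with rotation set $I$. By minimality, any of its invariant probability measures is non-atomic and has full support. The Oxtoby--Ulam theorem gives an area-preserving conjugate with the same rotation set.

(ii)$\Rightarrow$(iii) is immediate.

(iii)$\Rightarrow$(i). Let $f$ be minimal with $\rho(F)=I$. By \cite[Theorem II]{KPS}, the set $I$ is a segment of irrational slope without rational points. Suppose, for a contradiction, that the line containing $I$ has a rational point $p/q$. We move this point to infinity, using the renormalization of Kwapisz \cite[Section 2]{Kw02}, which was extended to homeomorphisms in \cite{BCL}. We give the argument because we need to keep track of minimality.

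Since $\T^2$ is connected, all non-zero powers of $f$ are minimal. Replacing $F$ by $F^q-p$ or by its inverse, we may therefore assume that
$$\rho(F)=\{t\,(1,\omega)\mid t\in[a,b]\},\qquad 0<a<b .$$
Let $T_1$ and $T_2$ be the unit translations in the two coordinates. For $m\geq0$, the first coordinate of $F^m(z)-z$ is at least $am/2$ minus a constant. Hence $\langle F,T_2\rangle\simeq\Z^2$ acts freely, properly discontinuously and cocompactly on the plane. The quotient is a closed surface with fundamental group $\Z^2$, so it is a torus. Consequently, there is a homeomorphism $\Phi$ of $\R^2$ such that
$$\Phi F\Phi^{-1}=T_1\qquad\text{and}\qquad\Phi T_2\Phi^{-1}=T_2 .$$
The map $G=\Phi T_1\Phi^{-1}$ commutes with $T_1$ and $T_2$, so it lifts a torus homeomorphism $g$ isotopic to the identity. All orbits of $\langle F,T_1,T_2\rangle$ are dense in $\R^2$. The same holds for the conjugate group $\langle G,T_1,T_2\rangle$, so $g$ is minimal.

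Let $Q$ be a compact set containing $[0,1]^2$ and $\Phi^{-1}([0,1]^2)$. For $z,z'\in Q$ and $n,m,l\in\Z$, we have
$$G^n(\Phi(z))=\Phi(z')+(m,l)\iff F^m(z')=z+(n,-l).$$
Given $(z,n)$, we can find $(z',m,l)$ for which this holds. Given $(z',m)$, we can likewise find $(z,n,l)$. Along any sequence of solutions, $n\to+\infty$ if and only if $m\to+\infty$. In that case, $(n,-l)/m\to t\,(1,\omega)$ if and only if $(m,l)/n\to(1/t,-\omega)$. It follows that
$$\rho(G)=[1/b,1/a]\times\{-\omega\}.$$
This segment has rational slope, which contradicts \cite[Theorem II]{KPS} applied to $g$.
\end{proof}

\section{Cuts induced by overtaking orbits}\label{sec:cuts}

We now prepare the proof of Theorem \ref{thm:C}, with notation independent of the previous sections. Let $F$ be any lift of a torus homeomorphism isotopic to the identity. Let $\mu$ and $\mu'$ be ergodic measures with distinct rotation vectors $v$ and $v'$. Let $\xi$ be a non-zero linear form with $\xi(v)=\xi(v')=\alpha$, and assume that there is $L>0$ such that
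\begin{equation}\label{eq:dev}
\xi(F^n(z)-z)\leq n\alpha+L,\qquad \forall z\in\R^2,\ \forall n\geq0 .
\end{equation}
Choose a linear form $\lambda$ with $\lambda(v)<\lambda(v')$. Arguments of vectors are measured in the complex coordinate $\xi+i\lambda$.

A typical orbit of $\mu'$ overtakes a typical orbit of $\mu$ in the direction of $\lambda$. We will show that the orbits passing on one side and those passing on the other form a cut for a total preorder. This is the counterpart, in our setting, of the cuts of \cite[Theorem A]{Sch}. Winding numbers of orbits with different rotation vectors were used in a related way in \cite{KPS}.

\subsection{Relative trajectories}

Let $(F_t)_{t\in[0,1]}$ be an isotopy from $\Id$ to $F$ that commutes with the integer translations. Extend it to all real times by $F_{n+t}=F_t\circ F^n$. For $x\neq y$, the \emph{relative trajectory}
$$\Gamma_{x,y}(t)=F_t(y)-F_t(x)$$
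is a path in $\R^2\setminus\{0\}$.

\begin{definition}
We say that $y$ \emph{overtakes} $x$ if there is $t_0>0$ such that
\begin{equation}\label{eq:overtake}
\lambda(\Gamma_{x,y}(t))\geq1\quad\text{and}\quad\lambda(\Gamma_{x,y}(-t))\leq-1,\qquad\forall t\geq t_0 .
\end{equation}
In this case, let $\vartheta$ be the continuous argument of $\Gamma_{x,y}$ that lies in $(-\pi,0)$ for $t\leq-t_0$. The \emph{side index} $W(x,y)$ is the integer such that $\vartheta(t)\in(0,\pi)+2\pi W(x,y)$ for $t\geq t_0$.
\end{definition}

A straight passage on the side $\xi>0$ has index $0$, and one on the side $\xi<0$ has index $-1$.

\begin{lemma}\label{lem:locconst}
For each $t_0>0$, the set of pairs $(x,y)$ satisfying \eqref{eq:overtake} is closed in $\R^2\times\R^2$, and $W$ is locally constant on it.
\end{lemma}

\begin{proof}
The conditions \eqref{eq:overtake} are closed, and they force $x\neq y$. On this set, $\vartheta(-t_0)$ depends continuously on $(x,y)$. So does $\vartheta(t_0)$, which determines $W(x,y)$.
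\end{proof}

\subsection{A total preorder on orbits}

We use a standard construction from the theory of bounded deviations (compare \cite{Jag,KP}). For $s\in\R$, set
$$H_s=\{\xi<s\},\qquad O_s=\bigcup_{n\geq0}F^n(H_{s-n\alpha}).$$
The set $O_s$ is open. It is connected, because each term of the union is connected and contains some half-plane $H_{s'}$. In the sphere $\R^2\cup\{\infty\}$, consider the component of the complement of $O_s$ that contains $\infty$, and let $U_s\subset\R^2$ be the complement of this component. Then $U_s$ is open, connected and simply connected, and it increases with $s$. Using \eqref{eq:dev}, we obtain
$$H_s\subset U_s\subset H_{s+L},\qquad F(U_s)\subset U_{s+\alpha},\qquad U_s+p=U_{s+\xi(p)}\quad(p\in\Z^2).$$

We preorder the points of the plane by the function
$$\theta(z)=\inf\{s\in\R\mid z\in U_s\}.$$
This function is upper semicontinuous, $\theta-\xi$ is bounded and $\Z^2$-periodic, and $\theta\circ F\leq\theta+\alpha$. The periodic function $\theta\circ F-\theta-\alpha$ is non-positive and has integral zero for $\mu$ and for $\mu'$. So it vanishes almost everywhere for both measures.

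For $R>0$, let $\Omega_{s,R}$ be the set of points $z$ that can be joined to $H_s$ by a path contained in $U_s\cap\{|\lambda-\lambda(z)|<R\}$. This set is open and increases with $s$. For $\delta>0$, define
$$Z_{\delta,R}=\{z\in\R^2\mid z\in\Omega_{s,R}\text{ for some }s<\theta(z)+\delta\}.$$
It is $\Z^2$-invariant, and it is Borel because rational values of $s$ suffice. For fixed $\delta$, the sets $Z_{\delta,R}$ with $R$ an integer cover the plane.

Let $X$ be the set of points $x\in\R^2$ with the following properties:
\begin{enumerate}[label=\textbf{(P\arabic*)},leftmargin=1.3cm]
\item $(F^n(x)-x)/n\to v$ as $n\to\pm\infty$.
\item $\theta(F^n(x))=\theta(x)+n\alpha$ for all $n\in\Z$.
\item For every rational $\delta>0$, there is $R$ such that $F^n(x)\in Z_{\delta,R}$ for infinitely many positive and infinitely many negative $n$.
\end{enumerate}
Define $Y$ in the same way, with $v'$ in place of $v$. By Birkhoff's theorem and Poincar\'e recurrence, $X$ has full $\tilde\mu$-measure and $Y$ has full $\tilde\mu'$-measure. By (P1), for $x\in X$ and $y\in Y$ we have $\lambda(\Gamma_{x,y}(t))\to\pm\infty$ as $t\to\pm\infty$. So the relative trajectory is proper, and $y$ overtakes $x$.

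\begin{proposition}\label{prop:cut}
For all $x\in X$ and $y\in Y$, we have
$$\theta(y)>\theta(x)\implies W(x,y)=0,\qquad\quad \theta(y)<\theta(x)\implies W(x,y)=-1 .$$
\end{proposition}

\begin{proof}
Suppose first that $\theta(y)>\theta(x)$. Choose a rational $\delta>0$ such that $s=\theta(x)+\delta<\theta(y)$. Write $x_n=F^n(x)$, $y_n=F^n(y)$ and $U^n=U_{s+n\alpha}$. By (P2), we have $x_n\in U^n$ and $y_n\notin U^n$ for every $n\in\Z$. Since $U^n$ is simply connected, the map $z\mapsto y_n-z$ has a continuous argument $\beta_n:U^n\to\R$. On $H_{s+n\alpha}$ we have $\xi(y_n-z)>0$, and we normalize $\beta_n$ to take values in $(-\pi/2,\pi/2)$ there.

We claim that, for $z\in U^n$, the difference $\beta_{n+1}(F(z))-\beta_n(z)$ equals the change of argument of $F_t(y_n)-F_t(z)$ over $t\in[0,1]$. Both quantities are continuous in $z$, and they agree modulo $2\pi$. Both tend to $0$ as $z$ goes to infinity along the negative real axis, because $F_t-\Id$ is uniformly bounded for $t\in[0,1]$. As $U^n$ is connected, the claim follows. Taking $z=x_n$, we see that $\Gamma_{x,y}$ has a continuous argument whose value at each integer $n$ is $\beta_n(x_n)$.

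Let $R$ be given by (P3) for $x$ and $\delta$. There are arbitrarily large $n$ such that $x_n\in Z_{\delta,R}$ and $\lambda(y_n-x_n)>R$. For such $n$, some path in $U^n$ joins $H_{s+n\alpha}$ to $x_n$ through points $z$ with $\lambda(y_n-z)>0$. The function $\beta_n$ starts in $(0,\pi/2)$ on this path and cannot leave $(0,\pi)$. Thus $\beta_n(x_n)\in(0,\pi)$. In the same way, $\beta_n(x_n)\in(-\pi,0)$ for infinitely many negative $n$. Hence $W(x,y)=0$.

Suppose now that $\theta(y)<\theta(x)$. The same argument, with the roles of $x$ and $y$ exchanged, gives a continuous argument of $-\Gamma_{x,y}$ that lies in $(0,\pi)$ near $-\infty$ and in $(-\pi,0)$ near $+\infty$. Subtracting $\pi$ from it gives $\vartheta$, so $W(x,y)=-1$.
\end{proof}

\section{Proof of Theorem \ref{thm:C}}

We prove a slightly more general statement, which does not refer to the interior of the rotation set.

\begin{theorem}\label{thm:general}
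In the setting of Section \ref{sec:cuts}, assume that $v'-v$ has irrational slope. Assume also that there is a linear form $\psi$, linearly independent from $\xi$, such that $\psi(F^n(z)-z-nv)$ is bounded above for $z\in\R^2$ and $n\geq0$. Then $v\in\Q^2$ or $v'\in\Q^2$.
\end{theorem}

\begin{remark}
Theorem \ref{thm:C} follows from this statement. The endpoints $v$ and $v'$ of an edge are extreme points, so they are rotation vectors of ergodic measures. Let $\xi$ be a non-zero form whose maximum on $\rho(F)$ is attained along the edge. Since $v$ is a corner, some form $\psi$ independent from $\xi$ attains its maximum on $\rho(F)$ at $v$. The theorem of Le Calvez and Tal stated in Section \ref{sec:rot} gives both \eqref{eq:dev} and the bound for $\psi$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Suppose that neither $v$ nor $v'$ is rational. We will find two nearby points of $Y$ that lie on opposite sides of the cut induced by a point of $X$, in contradiction with Lemma \ref{lem:locconst}.

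The function $m(z)=\sup_{n\geq0}\psi(F^n(z)-z-nv)$ is bounded, Borel and $\Z^2$-periodic. It satisfies
$$m(z)\geq\psi(F(z)-z-v)+m(F(z)).$$
Both sides have the same integral with respect to $\mu$, so they are equal almost everywhere. Define $\Pi:\R^2\to\R^2$ by $\xi\circ\Pi=\theta$ and $\psi\circ\Pi=\psi+m$. Then $\Pi-\Id$ is bounded, Borel and $\Z^2$-periodic. After removing a null set from $X$, we have
\begin{equation}\label{eq:Pi}
\Pi(F^n(x))=\Pi(x)+nv,\qquad\forall x\in X,\ \forall n\in\Z .
\end{equation}
In particular, $F^n(x)-x-nv$ is bounded independently of $x\in X$ and $n\in\Z$.

\begin{claim}\label{claim:dense}
For every bounded open interval $J$, there is a bounded set $X_0\subset X$ such that $\theta(X_0)\cap J$ is dense in $J$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:dense}]
By \eqref{eq:Pi}, the measure $\Pi_*\tilde\mu$ is invariant under $\Z^2$ and under translation by $v$. Its support is therefore invariant under the closure of $\Z^2+\Z v$. Since $v\notin\Q^2$, this closure projects to an infinite closed subgroup of $\T^2$, so it contains a line of rational slope. Hence the support contains a line of rational slope. The kernel of $\xi$ has irrational slope, so this line contains a segment $\Lambda$ with $\xi(\Lambda)\supset J$. Every point of $\Lambda$ lies in the closure of $\Pi(X)$. We can thus take for $X_0$ the set of points $x\in X$ such that $\Pi(x)$ is within distance $1$ of $\Lambda$.
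\end{proof}

\begin{claim}\label{claim:nonconstant}
The function $\theta$ is not constant on any bounded Borel set $Y_1\subset Y$ with $\tilde\mu'(Y_1)>0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:nonconstant}]
By Poincar\'e recurrence, there are $y\in Y_1$, $n_j\to+\infty$ and $p_j\in\Z^2$ such that $F^{n_j}(y)-p_j\in Y_1$. By (P1), we have $p_j/n_j\to v'$. If $\theta$ is constant on $Y_1$, then (P2) gives $\xi(p_j)=n_j\alpha$. So all the points $p_j/n_j$ lie on the line $\{\xi=\alpha\}$. This line has irrational slope, hence at most one rational point. The sequence $p_j/n_j$ is therefore constant, and $v'$ is rational, contrary to our assumption.
\end{proof}

By Egorov's theorem, there is a bounded Borel set $Y_0\subset Y$ of positive $\tilde\mu'$-measure on which the convergence in (P1) is uniform. Apply Claim \ref{claim:dense} to a bounded open interval $J\supset\theta(Y_0)$. As $t\to\pm\infty$, the quotient $\Gamma_{x,y}(t)/t$ tends to $v'-v$ uniformly on $X_0\times Y_0$. So \eqref{eq:overtake} holds on $X_0\times Y_0$ with a single value of $t_0$. By Lemma \ref{lem:locconst}, the index $W$ is defined and locally constant on the compact set $\overline{X_0}\times\overline{Y_0}$. Consequently, there is $r>0$ such that
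\begin{equation}\label{eq:same}
W(x,y)=W(x,y')\qquad\text{for all } x\in X_0\text{ and } y,y'\in Y_0\text{ with }\|y-y'\|<r .
\end{equation}

Choose a Borel set $Y_1\subset Y_0$ of positive measure and diameter less than $r$. By Claim \ref{claim:nonconstant}, it contains points $y,y'$ with $\theta(y)<\theta(y')$. By the choice of $X_0$, there is $x\in X_0$ with $\theta(y)<\theta(x)<\theta(y')$. Proposition \ref{prop:cut} gives $W(x,y)=-1$ and $W(x,y')=0$, which contradicts \eqref{eq:same}.
\end{proof}

\begin{remark}
The maps of Theorem \ref{thm:B} satisfy \eqref{eq:dev}, because they preserve $\F$. Applying Theorem \ref{thm:general} at each endpoint of their rotation set, we get
$$\sup_{n\geq1}\bigl(\max\varphi_{F^n}-nb\bigr)=+\infty\qquad\text{and}\qquad\inf_{n\geq1}\bigl(\min\varphi_{F^n}-na\bigr)=-\infty .$$
So these maps have unbounded deviations beyond both ends of the segment. Such deviations cannot occur when the rotation set has non-empty interior, and this accounts for the contrast between Theorems \ref{thm:A} and \ref{thm:C}.
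\end{remark}

\end{document}
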